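# A bounded Mather–Thurston theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a smooth manifold of dimension $3$ or at least $5$. We prove that the identity component of its compactly supported homeomorphism group, or $C^r$ diffeomorphism group, has vanishing real bounded cohomology in all positive degrees. We prove the same for $S^4$. The three-dimensional case rests on a multiple disjunction theorem for arcs in $3$-manifolds, the case excluded from the theorem of Goodwillie and Klein.

## 1. Introduction

Manifolds are smooth and second countable. For $M$ without boundary and $0\le r\le\infty$, let $G^r(M)$ be the group of $C^r$ diffeomorphisms (homeomorphisms if $r=0$) joined to the identity by a compactly supported isotopy. We regard it as a discrete group. Bounded cohomology $H_b^*$ has trivial real coefficients, and *boundedly acyclic* means that $H^k_b=0$ for all $k>0$.

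We consider the problem of computing $H_b^*(G^r(M))$. This decides, in particular, which characteristic classes of flat $M$-bundles with holonomy in $G^r(M)$ satisfy a Milnor–Wood inequality. For spheres the problem is raised in [FMN, Question 6.7]; see also [MN, Questions 7.3 and 7.4].

### Previous results

* Matsumoto and Morita [MM] proved that $\mathrm{Homeo}_c(\mathbb R^n)$ is boundedly acyclic. This was extended to open manifolds in which compact sets can be displaced by Monod and Nariman [MN] and by Campagnolo, Fournier-Facio, Lodha and Moraschini [CFLM]. Fournier-Facio, Monod and Nariman [FMN] treated $\mathbb R^n$ with no support condition.
* Monod and Nariman [MN] computed all degrees for $S^1$ and $D^2$, and low degrees for spheres and certain $3$-manifolds. For $S^3$ they reached degree $4$, answering a question of Ghys.
* Zhou [Z] proved that $\mathrm{Diff}^r_+(S^n)$ is boundedly acyclic for $n\ge4$ and $r\ge1$. He left open homeomorphisms and the cases $n=2,3$.
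* For general closed manifolds, the known results concern degree two. Burago, Ivanov and Polterovich [BIP] and Tsuboi [T] proved that $G^\infty(M)$ is uniformly perfect if $\dim M\ne2,4$. Hence $H_b^2$ injects into $H^2$.

### New results

**Theorem A.** *Let $M$ be a manifold without boundary of dimension $3$ or at least $5$, or let $M=S^4$. Then $G^r(M)$ is boundedly acyclic for every $0\le r\le\infty$.*

To our knowledge, $H_b^*(G^r(M))$ was not previously known for any closed $3$-manifold, or for any closed connected manifold of higher dimension other than a sphere. For $r=0$ it was not known for any closed manifold of dimension above one.

The conclusion is false for the circle, by the Milnor–Wood inequality, and for closed orientable surfaces of positive genus [BHW]. We do not settle $S^2$ or general $4$-manifolds.

**Corollary B.** *Let $0\le r\le\infty$.*

1. *If $M$ is closed and as in Theorem A, then $H_b^*(\pi_0\mathrm{Diff}^r(M))\to H_b^*(\mathrm{Diff}^r(M))$ is an isomorphism.*
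2. *The groups $\mathrm{Diff}^r_+(S^n)$ and $\mathrm{Homeo}_+(D^{n+1})$ are boundedly acyclic for all $n\ge3$.*
3. *For $M$ as in Theorem A, no nonzero class of positive degree in $H^*(G^r(M);\mathbb R)$ is bounded.*

*Proof.* Dividing by a boundedly acyclic normal subgroup does not change $H_b^*$ [MN, Proposition 2.4]. This gives (1). The group $\pi_0\mathrm{Diff}^r_+(S^n)$ is abelian, and $\mathrm{Homeo}_+(D^{n+1})\to\mathrm{Homeo}_+(S^n)$ is an isomorphism on $H_b^*$ [FMN]. This gives (2). Part (3) is immediate. ∎

Part (1) says that $B\mathrm{Diff}^r(M)^\delta\to B\mathrm{Diff}^r(M)$ is an isomorphism on bounded cohomology. It is the bounded analogue of the Mather–Thurston theorem for homeomorphisms, and it holds in every regularity.

Dimension three requires a second new result. Let $\mathrm{Emb}(Q,W)$ denote the space of smooth neat embeddings that agree with a given one on $\partial Q$. Write $Q_T=\bigsqcup_{a\in T}Q_a$.

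**Theorem C.** *Let $W$ be a compact $3$-manifold and $S$ a nonempty finite set. Let $Q_a$, $a\in S$, be disjoint neat submanifolds, each a finite union of arcs. Then*
$$\mathrm{Emb}(Q_S,W)\longrightarrow\operatorname*{holim}_{T\subsetneq S}\mathrm{Emb}(Q_T,W)$$
*is surjective on path components.*

This is the connectivity predicted by the formula of [GK, Theorem B], in the case that theorem excludes.

### Method

We use the main idea of Nariman's paper on Kontsevich's finiteness conjecture [N]. The discrete group acts on a very large complex of disjoint embedded submanifolds. One compares this complex with its topologized version by applying the Mather–Thurston theorem to the stabilizers, and inducts on the manifolds obtained by cutting.

We replace Nariman's spheres by cocores of handles. The bounded Mather–Thurston theorem needed for the stabilizers is the statement being proved, so we use a double induction. Cutting along a vertex lowers the handle index. Cutting along a higher simplex can produce a complicated manifold, but that manifold matters only in lower cohomological degree. Multiple disjunction then disposes of the topologized complex.

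The contractions by ultralimits follow [MN], and Section 6 follows the outline of [Z].

## 2. Preliminaries

### 2.1. Bounded cohomology

For a simplicial or semi-simplicial set $K$, let $H_b^*(K)$ be the cohomology of $\ell^\infty(K_\bullet)$. We use three facts.

**(B1)** A weak equivalence of Kan complexes, connected or not, induces an isomorphism on $H_b^*$. Indeed, it is a simplicial homotopy equivalence, and prism operators are bounded.

**(B2)** If $K$ is a connected Kan complex, then $H_b^*(K)\cong H_b^*(\pi_1K)$. A surjection of groups with amenable kernel induces an isomorphism on $H_b^*$ [Gr, FM].

**(B3)** A group $\Gamma$ has *commuting $\mathbb Z$-conjugates* if for each finitely generated $H\le\Gamma$ there is $t\in\Gamma$ with $[H,t^pHt^{-p}]=1$ for all $p\ge1$. Such a group is boundedly acyclic [CFLM, Theorem 1.3].

Call a class of connected Kan complexes **uniformly $k$-acyclic** if $H_b^j(\bigsqcup_iK_i)=0$ for $0<j\le k$ and every family $(K_i)$ of its members, with repetitions allowed. Equivalently, there is a constant $c$ such that, on every member, each bounded cocycle $z$ of degree $1,\dots,k$ has a primitive of norm at most $c\|z\|$. A single boundedly acyclic complex forms such a class, by the open mapping theorem.

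**Lemma 2.1.** *Let $f:E\to B$ be a Kan fibration of Kan complexes whose fibres form a uniformly $k$-acyclic class, $k\ge0$. Then the complex $\ell^\infty(E_\bullet)/f^*\ell^\infty(B_\bullet)$ has no cohomology in degrees $\le k$.*

*Proof.* We use Dress's construction. Let $K_{p,s}$ be the set of pairs $b:\Delta^p\to B$, $w:\Delta^p\times\Delta^s\to E$ with $fw=b\circ\mathrm{pr}_1$.

For fixed $s$, evaluation at a vertex of $\Delta^s$ is a trivial fibration $K_{\bullet,s}\to E$. By (B1), the double complex $\ell^\infty(K_{p,s})$ computes $H_b^*(E)$.

For fixed $p$, the complex $K_{p,\bullet}$ is a disjoint union, indexed by $B_p$, of Kan complexes weakly equivalent to fibres of $f$. So the other spectral sequence has $E_1^{p,0}=\ell^\infty(B_p)$ and $E_1^{p,s}=0$ for $0<s\le k$. Its edge map is $f^*$. Hence $f^*$ is bijective on $H_b^j$ for $j\le k$ and injective for $j=k+1$. ∎

### 2.2. Cubes

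An $S$-cube $X$ is a contravariant functor on the subsets of a finite set $S$. Put
$$\partial X=\operatorname*{holim}_{T\subsetneq S}X_T,\qquad L_TX=\lim_{T'\subsetneq T}X_{T'}.$$
The cube is *cartesian* if $X_S\to\partial X$ is a weak equivalence, and *$0$-cartesian* if this map is surjective on $\pi_0$.

**(F)** Let $X\to B$ be a map of $S$-cubes with $B$ cartesian. Then $X$ is $0$-cartesian if and only if the cube of homotopy fibres over every $b\in B_S$ is $0$-cartesian.

This holds because $X_S\to\partial X$ is a map over $B_S\simeq\partial B$. It applies if $B$ is constant in one direction. It also applies if $|S|\ge2$ and $B_T=\prod_{a\in T}B_{\{a\}}$.

We use Reedy fibrant replacements of contravariant diagrams on posets in which each element has finitely many predecessors. After replacement, limits over downward closed subposets are homotopy limits, and the restriction maps between these limits are Kan fibrations. A Kan fibration that is surjective on $\pi_0$ is surjective in every simplicial degree.

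Let $A$ be an infinite set. Let $Y$ be a contravariant functor from finite subsets of $A$ to Kan complexes, with $Y(\emptyset)=*$. Define
$$Y_q=\bigsqcup_{(a_0,\dots,a_q)\text{ distinct}}Y(\{a_0,\dots,a_q\}).\tag{1}$$
This is semi-simplicial in $q$. Write $Y_{q,k}$ for its set of $k$-simplices.

**Lemma 2.2.** *Let $(Y^i)_{i\in I}$ be a family of such functors. Suppose each restricts to a $0$-cartesian cube on the subsets of every nonempty finite $S\subset A$. Then the double complex $\ell^\infty(\bigsqcup_iY^i_{q,k})$ has no total cohomology in positive degrees.*

*Proof.* By (B1) we may assume each $Y=Y^i$ is Reedy fibrant. Then $Y(S)\to L_SY$ is surjective in every degree.

Fix $k$ and $a\in A$. We choose sections $s_a:Y(S)_k\to Y(S\cup a)_k$ of the restriction maps, for $S\not\ni a$, natural in $S$. We do so by induction on $|S|$. The element $y\in Y(S)_k$ and the elements $s_a(y|_T)$, $T\subsetneq S$, define a simplex of $L_{S\cup a}Y$. Let $s_a(y)$ be any lift of it.

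Placing $a$ first in the tuple, we get $d_0s_a=\mathrm{id}$ and $d_{j+1}s_a=s_ad_j$. For a nonprincipal ultrafilter $\omega$ on $A$, the formula
$$(h\varphi)(y)=\lim_{a\to\omega}\varphi(s_ay)$$
defines a contraction of norm at most one of the complex in the $q$-direction, augmented by $\ell^\infty(I)$. The total cohomology is therefore the bounded cohomology of the constant simplicial set $I$. ∎

### 2.3. The complex $\overline B(M)$

Fix $r$ and write $G=G^r(M)$. Let $\mathbb G$ be the simplicial group of continuous families $\Delta^k\to G$, for the $C^r$ topology, with support in a common compact set. Put
$$\overline B(M)=\mathbb G/G.$$
Its $k$-simplices can be identified with the families that equal the identity at the initial vertex. It is a Kan complex with one vertex.

Its fundamental group is the group $\widetilde G$ of homotopy classes of compactly supported isotopies starting at the identity. This is an extension of $G$ with abelian kernel $\pi_1\mathbb G$. By (B2),
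$$H_b^*(\overline B(M))\cong H_b^*(G).\tag{2}$$

Call $M$ *displaceable* if for each compact $C\subset M$ there is $t\in G$ with $t^p(C)\cap C=\emptyset$ for all $p\ge1$. A product $N\times\mathbb R$ is displaceable, by a cut-off translation.

The interior of a compact handlebody with handles of index $<n/2$, where $n=\dim M$, is also displaceable (compare [BIP]). Any compact set can be pushed close to the spine, and general position moves the spine off itself. So for a large compact $V\supset C$ there are $\psi_1,\psi_2\in G$ such that $\psi_1(V)$ and $\psi_2(V)$ are disjoint subsets of $V$. Take $t=\psi_2^{-1}\psi_1\psi_2$.

**Lemma 2.3.** *The complexes $\overline B(M)$ with $M$ displaceable form a uniformly $k$-acyclic class for every $k$.*

*Proof.* Given a family $(M_i)$, each $\widetilde G(M_i)$ has commuting $\mathbb Z$-conjugates, because isotopies with disjoint supports commute. Their product has the same property. By (B2) and (B3), $\prod_i\overline B(M_i)$ is boundedly acyclic. Each factor is a retract of this product and inherits its bounds on primitives. ∎

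### 2.4. Results from manifold topology

Let $W$ be a compact $n$-manifold with interior $M$.

**(M1) Isotopy extension.** Consider a $\Delta^k$-family of open $C^r$ embeddings into $W$ of a neighbourhood of a compact set $C\supset\partial W$. Suppose it is the inclusion at one vertex and near $\partial W$. Then it agrees near $C$ with a simplex of $\mathbb G$. For $r=0$ see [EK]. For $r\ge1$ we also use the usual version for families of embedded submanifolds.

**(M2) Approximation.** If $n=3$ or $n\ge5$, each element of $G$ is a uniform limit of smooth diffeomorphisms belonging to $G$. For $r=0$ and $n\ge5$, apply the small-isotopy form of "concordance implies isotopy" [KS, Essay I, Theorem 4.1] to the pulled-back smooth structure. For $r=0$ and $n=3$ this is the Moise–Munkres approximation theorem [Mu], together with local contractibility [EK].

**(M3) Smoothing theory.** Let $n\ne4$, and let $N\subset W$ be an open set containing $\partial W$. The square
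$$\begin{array}{ccc}\mathrm{Emb}^{\rm Diff}_\partial(N,W)&\to&\mathrm{Emb}^{\rm Top}_\partial(N,W)\\ \downarrow&&\downarrow\\ \mathrm{Bun}^{O}_\partial(TN,TW)&\to&\mathrm{Bun}^{\rm Top}_\partial(TN,TW)\end{array}$$
is homotopy cartesian. The bottom row consists of the spaces of vector bundle maps and of microbundle maps, relative to the boundary. See [BL] and [KS, Essay V], and the proof of [KK, Theorem 5.22] for this form.

**(M4) Multiple disjunction** [GK, Theorem B]. Let $Q_a\subset W$, $a\in S$, be disjoint compact neat $d$-dimensional submanifolds, with $|S|\ge2$ and $(n,d)\ne(3,1)$. Then the map from $\mathrm{Emb}(Q_S,W)$ to $\operatorname{holim}_{T\subsetneq S}\mathrm{Emb}(Q_T,W)$ is $\big(3-n+|S|(n-d-2)\big)$-connected. Here $0$-connected means surjective on $\pi_0$.

## 3. Multiple disjunction for arcs in 3-manifolds

### 3.1. A path-lifting lemma

The following proof adapts Moore's argument that simplicial groups are Kan complexes.

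**Lemma 3.1.** *Let $\mathcal S$ be a $J$-cube of simplicial sets, with $J\ne\emptyset$. Suppose that for each nonempty $T\subset J$, the map $\mathcal S_T\to L_T\mathcal S$ has the right lifting property for all vertex inclusions $\Delta^0\to\Delta^k$. Let $u,w$ be vertices of $\mathcal S_J$.*

*Then each path from $u$ to $w$ in $\partial|\mathcal S|$ is homotopic, relative to its endpoints, to the image of a path in $|\mathcal S_J|$ from $u$ to some vertex $w'$. The vertex $w'$ has the same image as $w$ in each $\mathcal S_T$ with $T\ne J$.*

*Proof.* Let $F\mathcal S_T$ be the Dwyer–Kan loop groupoid [DK]. Its objects are the vertices of $\mathcal S_T$. In degree $k$ it is freely generated by the $(k+1)$-simplices, each joining its vertices $0$ and $1$, except that the simplices $s_0z$ are identities. The simplicial set $F\mathcal S_T(u,w)$ is naturally weakly equivalent to the space of paths from $u$ to $w$.

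We compose from left to right and write $\rho_j$ for the structure maps that delete $j$. In Steps 1 and 2 we fix a degree $k$. Let $P_T(v)$ be the set of morphisms of degree $k$ starting at the image of a vertex $v$.

*Step 1. Let $m\in R\subset J$ and let $v$ be a vertex of $\mathcal S_R$. There are maps $\theta:P_T(v)\to P_{T\cup m}(v)$, for $T\subset R\setminus m$, such that*
$$\rho_m\theta=\mathrm{id},\qquad\rho_j\theta=\theta\rho_j\quad(j\in T),\qquad\theta(1)=1.$$

The set $P_T(v)$ is the vertex set of a Cayley graph whose edges are labelled by $(k+1)$-simplices. This graph is a tree rooted at $1$, with loops attached for the labels $s_0z$. We construct $\theta$ as a map of graphs, by induction on $|T|$ and then outwards from the root.

Let $\epsilon$ be a tree edge with label $x$, and suppose $\theta$ is defined at its endpoint $p$ nearer the root. The label $x$ and the labels of $\theta(\rho_j\epsilon)$, $j\in T$, form a simplex of $L_{T\cup m}\mathcal S$. The target of $\theta(p)$ lifts one vertex of this simplex. The hypothesis gives a lift of the whole simplex, which we take as the label of $\theta(\epsilon)$.

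If $\epsilon$ is a loop, the same labels form a simplex $s_0z$ of $L_{T\cup m}\mathcal S$. We lift $z$ and apply $s_0$. This completes Step 1.

*Step 2. For $R\ne\emptyset$, the map $P_R(u)\to L_RP(u)$ is surjective.*

Let $(p_j)_{j\in R}$ be a compatible family. Suppose $p\in P_R(u)$ satisfies $\rho_jp=p_j$ for $j$ in a subset $I$, and let $m\in R\setminus I$. Let $v$ be the target of $p$. Then
$$c=(\rho_mp)^{-1}p_m\in P_{R\setminus m}(v)$$
satisfies $\rho_jc=1$ for $j\in I$. So $p\,\theta(c)$ has the required image for every $j\in I\cup m$. Start with $I=\emptyset$ and repeat.

*Step 3.* We claim that the diagram $H_T=F\mathcal S_T(u,w)$, $T\subsetneq J$, is Reedy fibrant. Each $H_T$ is nonempty, because a path is given. A vertex of $H_T$ identifies the diagram below $T$ with the diagram of simplicial groups $A_{T'}=F\mathcal S_{T'}(u,u)$. In particular $H_\emptyset$ is Kan.

Let $T\neq\emptyset$, and let $a$ be a simplex of $L_TA$ with trivial initial vertex. Lift it to $p\in P_T(u)$ by Step 2. If $p_0$ is the constant simplex at the initial vertex of $p$, then $pp_0^{-1}\in A_T$ also lifts $a$. Hence $A_T\to L_TA$ is surjective on Moore complexes in positive degrees. It is therefore a Kan fibration [Q, II.3], which proves the claim.

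The given path is a point of $\operatorname{holim}H$. By the claim, it is homotopic to a vertex of $\lim H$. Step 2 in degree $0$ lifts this vertex to an edge path in $\mathcal S_J$ starting at $u$. Its endpoint is the required $w'$. ∎

### 3.2. Proof of Theorem C

We induct on $|S|$, for all $W$ at once. The case $|S|=1$ is trivial, and $|S|=2$ is general position. Let $|S|\ge3$. Call two of the submanifolds $P$ and $Q$, and index the others by $J$.

**Step 1: reformulation.** Fix an embedding of $Q$. For $T\subset J$ put
$$E_T=\{(e,y)\in\mathrm{Emb}(P,W)\times\mathrm{Emb}(Q_T,W\setminus Q):e(P)\cap y(Q_T)=\emptyset\}.$$
Let $U_T\subset E_T$ be the subspace on which $e(P)\cap Q=\emptyset$.

By isotopy extension and (F), the theorem is equivalent to the following statement. For every embedding of $Q\sqcup Q_J$, the spaces of embeddings of $P$ into the complements of the subcollections of $\{Q\}\cup\{Q_j\}_{j\in J}$ form a $0$-cartesian cube.

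These cubes are also the fibres of the cube $U_\bullet\to E_\bullet$ over $\mathrm{Emb}(Q_\bullet,W\setminus Q)$. By (F) again, it suffices to prove that
$$U_J\longrightarrow E_J\times^h_{\partial E}\partial U\tag{3}$$
is surjective on $\pi_0$.

A point of the target consists of $z_0\in E_J$, $z_1\in\partial U$, and a path between them in $\partial E$. By general position we may assume $z_0\in U_J$. Fibring over $\mathrm{Emb}(P,W\setminus Q)$ and using the inductive hypothesis shows that $U_\bullet$ is $0$-cartesian. So we may also assume $z_1\in U_J$.

Let $K_T$ be the unreduced suspension of the simplex with vertex set $J\setminus T$, with poles $p_0,p_1$. Put $K=K_\emptyset$. Our point is now a compatible family of maps $K_T\to E_T$. Write these maps as $t\mapsto(e_t,y^T_t)$, and put $C_t=e_t(P)\cup Q$.

After a small perturbation fixing the poles, $e_t(P)\cap Q$ is finite for every $t$. This is multijet transversality: having $l$ distinct intersection points is a condition of codimension $l$ on $t$.

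**Step 2: nested neighbourhoods.** We claim that, after a further small perturbation of $e$, there are a triangulation of $K$ with the $K_T$ as subcomplexes and compact sets $N_\tau\subset W$, one for each simplex $\tau$, with these properties.

1. If $\tau\subset\tau'$, then $N_\tau\subset N_{\tau'}$. If $t\in\tau$, then $C_t\subset N_\tau$.
2. For each vertex $v$, we have $e_v(P)\cap Q=\emptyset$ and $N_v=C_v$.
3. If $\dim\tau>0$ and $v$ is a vertex of $\tau$, then $N_\tau$ is a regular neighbourhood of $C_v\cup\gamma$. Here $\gamma$ is a finite, possibly empty, union of disjoint arcs from $e_v(P)$ to $Q$, with interiors off $C_v$.
4. $N_\tau$ misses $\partial Q_J$, and it misses $y_t^T(Q_T)$ whenever $t\in\tau\subset K_T$.

First fix $t$. At each point of $e_t(P)\cap Q$, choose a local height function whose derivative is nonzero along both arcs. This is possible even when the arcs are tangent. Choose a small box $D^2\times[-\varepsilon,\varepsilon]$ that both arcs cross monotonically from bottom to top, meeting only at the chosen point. Let $N$ be the union of these boxes with thin tubes around the rest of $C_t$.

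There is a $C^1$ neighbourhood $O$ of $e_t$ such that each $e\in O$ runs along the tubes as a core and crosses the boxes monotonically. If $e\in O$ misses $Q$, then each box contains a two-string braid. The box is then a regular neighbourhood of the two strings together with one arc joining them. So $N$ is a regular neighbourhood of $e(P)\cup Q\cup\gamma$, with $\gamma$ as in property 3. Call $(N,O)$ a *chart*. We can take $N$ inside any prescribed neighbourhood of $C_t$.

Let $m=\dim K$. Choose $\delta_m>0$ so that the $\delta_m$-neighbourhood of $C_t$ always misses $\partial Q_J$, and misses $y_t^T(Q_T)$ when $t\in K_T$.

Given $\delta_i$ with $i\geq1$, compactness gives a number $0<\delta_{i-1}<\delta_i$ and a finite open cover $\mathcal V_i$ of $K$ with the following property. Each $V\in\mathcal V_i$ has a chart $(N,O)$ such that, for all $t\in V$,
$$e_t\in O,\qquad\mathrm{Nbhd}_{\delta_{i-1}}(C_t)\subset N\subset\mathrm{Nbhd}_{\delta_i}(C_t).$$

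Triangulate $K$ so finely that each simplex lies in a member of each of $\mathcal V_1,\dots,\mathcal V_m$. For a simplex $\tau$ of dimension $i>0$, take $N_\tau$ from a member of $\mathcal V_i$ containing $\tau$. The displayed inclusions show that these sets are nested.

Finally perturb $e$, fixing the poles, so that $e_v$ misses $Q$ at every vertex $v$, and put $N_v=C_v$. A small perturbation preserves the conditions $e_t\in O$ and the disjointness from $y_t^T$. This proves the claim.

**Step 3: the lifting property.** Put
$$V_T(\tau)=\mathrm{Sing}\,\mathrm{Emb}(Q_T,W\setminus N_\tau).$$
This is contravariant in both $T$ and $\tau$. Let $\widehat V$ be a Reedy fibrant replacement over the product poset. For $T\ne\emptyset$ and a vertex $v$ of $\tau$, we claim that the Kan fibration
$$\widehat V_T(\tau)\longrightarrow\widehat V_T(v)\times_{L_T\widehat V(v)}L_T\widehat V(\tau)\tag{4}$$
is surjective.

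We may assume $\tau\ne v$. Let $W'$ be the exterior of a thin tube around $C_v$. By property 3, the cube $V_\bullet(\tau)\to V_\bullet(v)$, on the subsets of $T$, is equivalent to
$$\mathrm{Emb}(Q_\bullet,W'\setminus\gamma)\to\mathrm{Emb}(Q_\bullet,W').$$
Apply the inductive hypothesis in $W'$ to $\gamma$ and the $Q_j$, $j\in T$. There are at most $|J|+1=|S|-1$ of these submanifolds. Then fix the embedding of $\gamma$ and use (F). It follows that the displayed cube is $0$-cartesian, so (4) is surjective.

Order the vertices of $K$ to make it a simplicial set. Define $\mathcal S_T$ to have as $k$-simplices the pairs $(\sigma,y)$, where $\sigma$ is a $k$-simplex of $K$ and $y\in\widehat V_T(|\sigma|)_k$. Here $|\sigma|$ is the simplex spanned by $\sigma$.

The cube $\mathcal S$ satisfies the hypothesis of Lemma 3.1. Indeed, take a simplex $(\sigma,y)$ of $L_T\mathcal S$ and a lift of one of its vertices, lying over $v\in|\sigma|$. The Kan fibration $\widehat V_T(v)\to L_T\widehat V(v)$ extends this vertex to a simplex over the image of $y$. Surjectivity of (4) then gives the required lift.

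**Step 4: conclusion.** Define $\mathcal S'_T$ in the same way, using $V$ instead of $\widehat V$. The map $\mathcal S'_T\to\mathcal S_T$ is a weak equivalence, being the diagonal of a levelwise weak equivalence of bisimplicial sets.

By property 1, the formula $(\sigma,y)\mapsto(e\circ\sigma,y)$ defines a map $\mathcal S'_T\to\mathrm{Sing}\,E_T$. It sends the fibre $V_T(p_1)$ into $\mathrm{Sing}\,U_T$. By property 4, our maps $K_T\to E_T$ lift compatibly to $\mathcal S'_T$. So our point in the target of (3) comes from a point $(u,\lambda,w)$ of
$$|\mathcal S'_J|\times^h_{\partial|\mathcal S'|}\partial|V(p_1)|\;\simeq\;|\mathcal S_J|\times^h_{\partial|\mathcal S|}\partial|\widehat V(p_1)|,$$
where $u$ and $w$ are vertices of $\mathcal S_J$ over $p_0$ and $p_1$.

By Lemma 3.1, the path $\lambda$ lifts up to homotopy to a path in $|\mathcal S_J|$ from $u$ to a vertex $w'$ with the same images as $w$. In particular $w'\in\widehat V_J(p_1)$. So the component of $(u,\lambda,w)$ comes from $\pi_0\widehat V_J(p_1)=\pi_0V_J(p_1)$. Its image in the target of (3) therefore comes from $\pi_0U_J$. ∎

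## 4. The discrete and topologized complexes of cocores

Let $W$ be a compact $n$-dimensional handlebody with handles of index at most $h$, attached in order of index, where $h\ge1$. Put $M=\operatorname{int}W$ and $d=n-h$. The $h$-handles are copies of $D^h\times D^d$.

For $a\in A=\operatorname{int}D^h$, let $Q_a$ be the union of the cocores $\{a\}\times D^d$ of all the $h$-handles. The $Q_a$ are pairwise disjoint. The manifold $M\setminus Q_a$ is diffeomorphic to the interior of a handlebody with handles of index at most $h-1$.

Let $\mathbb G_a\le\mathbb G$ consist of the families that are the identity on a neighbourhood of $Q_a$. For a finite set $S\subset A$, define
$$Y(S)\subset\prod_{a\in S}\mathbb G/\mathbb G_a$$
to consist of the tuples $(g^a)$ such that the sets $g^a_t(Q_a)$ are pairwise disjoint for each parameter $t$. Formula (1) gives the **topologized complex** $Y_\bullet$.

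The **discrete complex** is the semi-simplicial $G$-set $X_q=Y_{q,0}$. An element $x\in X_0$ has a *label* $a$ and a *core* $|x|=g(Q_a)$. Write $x\perp y$ if the labels are distinct and the cores are disjoint. Then $X_q$ consists of the $(q+1)$-tuples whose entries are pairwise $\perp$. For $x\in X_q$, let $|x|$ be the union of the cores.

Call $(n,d)$ **admissible** if $n\ge3$, $n\ne4$ and $2d\le n$, or if $(n,d)=(4,0)$.

**Lemma 4.1.** *If $(n,d)$ is admissible, the augmented complex $\mathbb R\to\ell^\infty(X_\bullet)$ has a contraction whose component $\ell^\infty(X_{q+1})\to\ell^\infty(X_q)$ has norm at most $q+2$.*

*Proof.* Let $F\subset X_0$ be finite. We first find vertices $x'$, for $x\in F$, and a vertex $v$ such that
$$x\perp x',\qquad v\perp x',\qquad x\perp y\ \Rightarrow\ (x\perp y'\text{ and }x'\perp y').\tag{5}$$

If $x$ is represented by $(a,g)$, take $x'=(a',g)$ with $a'$ close to $a$. Choose the new labels distinct from each other and from the old ones. By compactness, the conditions in (5) not involving $v$ hold. If $d=0$, the cores are finite sets and $v$ clearly exists.

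Suppose $d>0$. By (M2) and transversality, we may perturb the $x'$ so that their cores $Z_1,\dots,Z_N$ are smooth and pairwise transverse. Choose an unused label $b$. It remains to move $Q_b$ off all the $Z_j$ by a compactly supported isotopy. For $2d<n$ this is general position.

Suppose $2d=n$, so that $d\ge3$. Assume an isotopic copy $Q'$ of $Q_b$ misses $Z_1,\dots,Z_{j-1}$ and is transverse to $Z_j$. The manifolds $Q'$ and $Z_j$ are homotopic relative to their boundaries to disjoint standard cocores. So the $\mathbb Z[\pi_1]$-valued intersection numbers of their component discs vanish. The intersection points thus come in pairs of opposite sign whose Whitney circles are null-homotopic in $M$.

We can choose these circles to avoid the finite sets $Z_j\cap Z_i$, $i<j$. They then lie in
$$M'=M\setminus(Z_1\cup\dots\cup Z_{j-1}).$$
They are null-homotopic in $M'$, since the $Z_i$ have codimension at least three. The Whitney trick in $M'$ removes all intersections of $Q'$ with $Z_j$. Induction on $j$ gives $v$.

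For a simplex with vertices in $F$, put
$$h_F(x_0,\dots,x_q)=(v,x_0',\dots,x_q')-\sum_{i=0}^q(-1)^i(x_0,\dots,x_i,x_i',\dots,x_q').$$
All terms are simplices, by (5). The cone and prism identities give $\partial h_F+h_F\partial=\mathrm{id}$ on augmented chains with vertices in $F$.

Choose an ultrafilter $\omega$ on the set of finite subsets of $X_0$ that contains $\{F:F\supset F_0\}$ for each finite $F_0$. Then $(h\varphi)(x)=\lim_{F\to\omega}\varphi(h_Fx)$ is the required contraction. ∎

**Lemma 4.2.** *If $(n,d)$ is admissible, the cube $T\mapsto Y(T)$, $T\subset S$, is $0$-cartesian for every nonempty finite $S\subset A$.*

*Proof.* Each $Y(a)=\mathbb G/\mathbb G_a$ is connected and each $Y(S)$ is nonempty. This settles $|S|\le2$.

Let $|S|\ge3$. The cube $T\mapsto\mathrm{Emb}(Q_T,W)$ is $0$-cartesian. For $(n,d)=(3,1)$ this is Theorem C. In the other admissible cases it follows from (M4), because
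$$3-n+|S|(n-d-2)\ \ge\ 2n-3d-3\ \ge\ 0.$$

By (F), it suffices to identify the following two cubes of homotopy fibres, taken over the standard points:
$$\Phi_T=\operatorname{hofib}\Big(Y(T)\to\prod_{a\in T}Y(a)\Big),\qquad\Psi_T=\operatorname{hofib}\Big(\mathrm{Emb}(Q_T,W)\to\prod_{a\in T}\mathrm{Emb}(Q_a,W)\Big).$$

Suppose $r\ge1$ or $d=0$. Replace the smooth embedding spaces by the naturally weakly equivalent simplicial sets $\mathrm{Emb}^r$ of $C^r$ embeddings that are standard near the boundary. Restriction $Y(a)\to\mathrm{Emb}^r(Q_a,W)$ is a Kan fibration, by isotopy extension. By definition, $Y(T)$ is the pullback of $\mathrm{Emb}^r(Q_T,W)$ along the product of these fibrations. Hence $\Phi\simeq\Psi$.

Suppose $r=0$ and $n\ne4$. Let $\mathcal E(T)$ be the simplicial set of germs along $\partial W\cup Q_T$ of open embeddings into $W$ that are the identity near $\partial W$. By (M1), $Y(a)$ is the standard component of $\mathcal E(a)$, and $Y(T)$ is the preimage of $\prod Y(a)$ in $\mathcal E(T)$. So $\Phi_T$ is the homotopy fibre of $\mathcal E(T)\to\prod\mathcal E(a)$. The same description holds in the smooth category.

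Apply (M3) to shrinking regular neighbourhoods of $\partial W\cup Q_T$ and pass to the filtered colimit. The spaces of bundle maps for $T$ are naturally equivalent to the products of those for the elements $a\in T$. Hence the square
$$\begin{array}{ccc}\mathcal E^{\rm Diff}(T)&\to&\mathcal E^{\rm Top}(T)\\ \downarrow&&\downarrow\\ \prod\mathcal E^{\rm Diff}(a)&\to&\prod\mathcal E^{\rm Top}(a)\end{array}$$
is homotopy cartesian. So the cubes $\Phi$ for $r=0$ and $r=\infty$ are equivalent. ∎

## 5. The induction

**Proposition 5.1.** *Let $(n,d)$ be admissible and $k\ge1$. Consider a class of handlebodies $W$ as in Section 4, with interiors $M$. Suppose that, as $W$ ranges over this class:*

* *(a) the complexes $\overline B(M\setminus|x|)$, $x\in X_0$, form a uniformly $k$-acyclic class;*
* *(b) for each $q\ge1$, the complexes $\overline B(M\setminus|x|)$, $x\in X_q$, form a uniformly $(k-1)$-acyclic class.*

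*Then the complexes $\overline B(M)$ form a uniformly $k$-acyclic class.*

*Proof.* For each $W$ put $Z_q=\mathbb G\times_GX_q$. There are maps
$$\overline B(M)\xleftarrow{\ p\ }Z_q\xrightarrow{\ f\ }Y_q,\qquad p[g,x]=gG,\quad f[g,x]=g\cdot x,$$
compatible with the face maps in $q$.

By (M1), every simplex of $Y_q$ has the form $g\cdot x$ with $x\in X_q$. Hence $f$ is the disjoint union, over representatives $x$ of the $G$-orbits in $X_q$, of the maps
$$\mathbb G/G_x\longrightarrow\mathbb G/\mathbb G_x,$$
where the subscripts denote stabilizers. These are Kan fibrations between Kan complexes.

The group $\mathbb G_x$ consists of the families in $\mathbb G$ with compact support in $M\setminus|x|$. Normalizing a family to be the identity at its initial vertex identifies the fibre:
$$\mathbb G_x/G_x=\overline B(M\setminus|x|).$$

Now take any family $(W_i)$ in the class. From here on, $Y$ and $Z$ denote the disjoint unions over $i$. Consider the double complex
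$$D^{q,s}=\ell^\infty(Z_{q,s})/f^*\ell^\infty(Y_{q,s}).$$
By Lemma 2.1 and the hypotheses, $D^{0,\bullet}$ has no cohomology in degrees $\le k$. Likewise, for $q\ge1$, the complex $D^{q,\bullet}$ has none in degrees $\le k-1$. So $H^j(\operatorname{Tot}D)=0$ for $j\le k$.

By Lemmas 2.2 and 4.2, $H^j(\operatorname{Tot}\ell^\infty(Y))=0$ for $j>0$. The long exact sequence gives
$$H^j(\operatorname{Tot}\ell^\infty(Z))=0\qquad(0<j\le k).$$

Finally, $G$ acts freely on $\mathbb G_s$. So $Z_{\bullet,s}$ is a disjoint union of discrete complexes $X_\bullet$, one for each $s$-simplex of $\bigsqcup_i\overline B(M_i)$. The contractions of Lemma 4.1 have a common bound, so they can be applied to all these copies at once. Thus $p$ induces an isomorphism
$$H_b^*\Big(\bigsqcup_i\overline B(M_i)\Big)\cong H^*(\operatorname{Tot}\ell^\infty(Z)).\qquad∎$$

**Proof of Theorem A for $n=3$ and $n\ge5$.** Fix $n$ and $r$. We prove the following statement by induction on $k$.

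> $(A_k)$ The complexes $\overline B(M)$, for all $n$-manifolds $M$ without boundary, form a uniformly $k$-acyclic class.

Statement $(A_0)$ says only that these complexes are connected. Assume $(A_{k-1})$.

Let $\mathcal M_h$ be the class of complexes $\overline B(\operatorname{int}W)$, where $W$ is a compact handlebody with handles of index at most $h$. For $h<n/2$ it is uniformly $k$-acyclic by Lemma 2.3.

Let $h\ge n/2$, and suppose $\mathcal M_{h-1}$ is uniformly $k$-acyclic. The pair $(n,n-h)$ is admissible. For $x\in X_0$ with label $a$, conjugation gives
$$\overline B(M\setminus|x|)\cong\overline B(M\setminus Q_a)\in\mathcal M_{h-1}.$$
This is hypothesis (a) of Proposition 5.1. For $x\in X_q$, the set $M\setminus|x|$ is open in $M$, so it is a smooth $n$-manifold. Hypothesis (b) therefore follows from $(A_{k-1})$. Hence $\mathcal M_h$ is uniformly $k$-acyclic.

After at most $n$ steps we reach $\mathcal M_n$, which accounts for the interiors of all compact $n$-manifolds.

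An arbitrary $M$ is an increasing union of such interiors $M_i$, and $\overline B(M)=\bigcup_i\overline B(M_i)$. Let $z$ be a bounded cocycle on $\overline B(M)$ of degree between $1$ and $k$. It has primitives on the $\overline B(M_i)$ of norm at most $c\|z\|$, where $c$ is the constant for $\mathcal M_n$. Their pointwise ultralimit is a primitive of $z$ with the same bound. This proves $(A_k)$.

The theorem now follows from (2). ∎

## 6. The four-sphere

We cut along points and then along arcs, as Zhou [Z] does for diffeomorphisms. The additional ingredient is a transitivity argument that also works for homeomorphisms.

**Proposition 6.1.** *If $M$ is the complement of $l\ge1$ points in $S^4$, then $G=G^r(M)$ is boundedly acyclic.*

*Proof.* For $l=1$ the manifold is displaceable. For $l\ge2$, write $M=\operatorname{int}W$, where $W$ is a $4$-ball with $l-1$ handles of index $3$. Form $X_\bullet$ as in Section 4, with $d=1$.

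We use two results of Monod and Nariman [MN, Proposition 3.2 and Theorem 3.3]. A relation is *generic* if every finite set of elements is related to a common element; its complex of pairwise related tuples is then connected and boundedly acyclic. If $G$ acts on such a complex, and the stabilizers in each simplicial degree are boundedly acyclic with uniform bounds on primitives, then $H_b^*(G)\cong H_b^*(X_\bullet/G)$.

We also use two general position facts.

* Let $C$ be a finite union of cores. A map from a compact polyhedron of dimension at most two into $W$ can be perturbed off $C$, relative to a subpolyhedron whose image already misses $C$. To see this, treat the cores one at a time: each is carried to a smooth $1$-manifold by a homeomorphism of $W$.
* Smooth systems of arcs in a $4$-manifold that are homotopic relative to their ends are ambient isotopic.

These facts move $Q_b$, for an unused label $b$, off any finite collection of cores. So $\perp$ is generic.

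*Transitivity.* We show that $G$ is transitive on simplices with given labels. Let $Z$ be a finite union of standard cores $Q_a$. Let $o$ be the standard vertex with another label, and suppose $|go|\cap Z=\emptyset$ for some $g\in G$. By induction on the number of vertices, it suffices to find $u\in G$ that is the identity near $Z$ and satisfies $uo=go$.

By fragmentation (for $r=0$ see [EK]), write $g=g_m\cdots g_1$, where $g_j\in G^r(\operatorname{int}B_j)$ for smooth closed balls $B_j\subset M$. Put $y_j=g_j\cdots g_1o$ and $C=\bigcup_{j=0}^m|y_j|$.

We may assume $Z\cap C=\emptyset$. Indeed, the two facts give $w\in G^\infty(M\setminus(|y_0|\cup|y_m|))$ with $w(Z)\cap C=\emptyset$. Replacing each $g_j$ by $w^{-1}g_jw$ replaces $C$ by $w^{-1}(C)$ and leaves $y_0$ and $y_m$ unchanged.

For each $j$, homotope $Z$ out of $B_j$, relative to its ends, and perturb the homotopy off $C$. This gives $w_j\in G^\infty(M\setminus C)$ with $w_j(Z)\cap B_j=\emptyset$. The element $u_j=w_j^{-1}g_jw_j$ is the identity near $Z$. Since $w_j$ fixes every $y_i$, we have $u_jy_{j-1}=y_j$. Take $u=u_m\cdots u_1$.

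Thus $X_\bullet/G$ is the complex of tuples of distinct labels. It is boundedly acyclic, because $\ne$ is a generic relation.

*Stabilizers.* By transitivity it suffices to consider standard simplices $x$. Removing a tubular neighbourhood of the first core from $W$ leaves a $4$-ball. The other cores form a system of arcs in this ball, which is unknotted by the second fact. Hence
$$M\setminus|x|\cong(\mathbb R^3\setminus\text{a finite set})\times\mathbb R,$$
and this manifold is displaceable.

The stabilizer $G_x$ contains $G^r(M\setminus|x|)$, and all its elements have compact support in $M\setminus|x|$. So it has commuting $\mathbb Z$-conjugates. The product argument of Lemma 2.3 gives uniform bounds on primitives. The proposition follows. ∎

**Proof of Theorem A for $S^4$.** Give $S^4$ one $0$-handle and one $4$-handle, so that $(n,d)=(4,0)$. For fixed $q$, all the complexes $\overline B(S^4\setminus|x|)$ with $x\in X_q$ are isomorphic. They are boundedly acyclic by Proposition 6.1 and (2). Proposition 5.1 therefore applies for every $k$, and (2) finishes the proof. ∎
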